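\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title{A $(p,q)$-theorem for unbounded homological shatter functions}
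\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cF$ be a finite family of non-empty subcomplexes of a $d$-dimensional simplicial complex $X$. We call $\cF$ a \emph{$(d,b)$-family} if $X$, and every intersection of at most $d$ members of $\cF$, has total mod $2$ Betti number at most $b$.

We prove that $(d,b)$-families have weak $\eps$-nets of size bounded in terms of $d$, $b$ and $\eps$, and that they satisfy the $(p,q)$-theorem for all $p\geq q\geq d+1$. In particular, this holds for polyhedra in $\R^d$ whose homological shatter function grows polynomially, the growth condition proposed by Kalai and Meshulam as a homological analogue of bounded VC-dimension. Earlier results required this function to be bounded or to grow very slowly.

The proof combines a bound on the homology of the sets of points that are common to a family with tolerance, and a nilpotence theorem for cohomology classes with trivial Steenrod squares.
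\end{abstract}

\section{Introduction}

Let $\cF$ be a finite family of non-empty sets. Its \emph{piercing number} $\tau(\cF)$ is the least size of a set that meets all its members. The family has the \emph{$(p,q)$-property} if any $p$ of its members include $q$ with a common point.

\begin{theorem}[Alon and Kleitman \cite{AK92}]
For $p\geq q\geq d+1$, a finite family of convex sets in $\R^d$ with the $(p,q)$-property has piercing number bounded in terms of $p$, $q$ and $d$.
\end{theorem}

Call $\cF$ \emph{$\eps$-heavy} if, for every probability distribution on $\cF$, some point lies in members of total weight at least $\eps$. By averaging, this holds whenever there is a probability measure that gives each member measure at least $\eps$. The proof of Alon and Kleitman has two halves. The \emph{fractional Helly theorem} says that if a positive fraction of the $(d+1)$-tuples intersect, then a positive fraction of all the sets have a common point. It shows that a family with the $(p,q)$-property is $\eps$-heavy for a suitable $\eps$. The \emph{weak $\eps$-net theorem} then bounds the piercing number of an $\eps$-heavy family. This scheme was carried out for good covers by Alon, Kalai, Matou\v{s}ek and Meshulam \cite{AKMM02}, and for families of bounded VC-dimension, such as semi-algebraic sets of bounded complexity, by Matou\v{s}ek \cite{Mat04}.

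Kalai and Meshulam proposed a topological condition that covers both convex and semi-algebraic sets. Write $\beta(Y)$ for the sum of the Betti numbers of $Y$ over $\F_2$. The \emph{homological shatter function} $\phi_\cF(m)$ is the maximum of $\beta$ over all intersections of at most $m$ members of $\cF$.

\begin{conjecture}[Kalai and Meshulam, see {\cite[Conjecture 1]{ABG26}} and \cite{BK22}]\label{conj:km}
Families in $\R^d$ with $\phi_\cF(m)=O(m^d)$ satisfy a fractional Helly theorem for $(d+1)$-tuples.
\end{conjecture}

When $\phi_\cF$ is bounded, both halves are available. Building on work of Pat\'akov\'a \cite{Pat} and of Holmsen and Lee \cite{HL21}, the following was proved.

\begin{theorem}[Goaoc, Holmsen and Pat\'akov\'a \cite{GHP}]\label{thm:ghp}
Let $p\geq q\geq d+1$, and let $\cF$ be a finite family of polyhedra in $\R^d$ with the $(p,q)$-property. If $\phi_\cF(m)\leq b$ for all $m$, then $\tau(\cF)$ is bounded in terms of $p$, $q$, $d$ and $b$.
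\end{theorem}

The theorem in \cite{GHP} is more general: it holds in spaces with a forbidden homological minor, and restricts only the Betti numbers below the dimension of that minor. Recently, Avvakumov, Bin and Goaoc \cite{ABG26} extended the underlying bound on the Radon number to shatter functions that diverge sufficiently slowly.

In these results the weak $\eps$-nets come from \cite{AKMM02}, which needs a fractional Helly theorem for the family of \emph{all intersections} of members of $\cF$. For polynomial $\phi_\cF$ these intersections have unbounded Betti numbers. A fractional Helly theorem for $\cF$ alone is not a substitute: the complements of the $k$-subsets of an $N$-set form a $(1-k/N)$-heavy family with piercing number $k+1$. Thus Conjecture \ref{conj:km} does not address the second half of the scheme, and leaves the following question open.

\begin{question}\label{q:main}
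Do the weak $\eps$-net theorem and the $(p,q)$-theorem hold for families with polynomial homological shatter function?
\end{question}

As in \cite{GHP}, we work with subcomplexes of a simplicial complex. Let $d,b\geq 1$. A \emph{$(d,b)$-family} is a finite family $\cF$ of non-empty subcomplexes of a finite simplicial complex $X$ of dimension at most $d$, such that $\beta(X)\leq b$ and $\phi_\cF(d)\leq b$. Finitely many compact polyhedra in $\R^d$ are subcomplexes of a triangulation of a large simplex, so for them the only condition is $\phi_\cF(d)\leq b$.

We answer Question \ref{q:main} affirmatively, with no assumption on the growth of $\phi_\cF$.

\begin{theorem}\label{thm:nets}
For all $d,b\geq1$ and $0<\eps<1$ there is an integer $k=k(d,b,\eps)$ such that every $\eps$-heavy $(d,b)$-family has piercing number at most $k$.
\end{theorem}

\begin{theorem}\label{thm:pq}
Let $p\geq q\geq d+1$. Every $(d,b)$-family with the $(p,q)$-property has piercing number bounded in terms of $p$, $d$ and $b$.
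\end{theorem}

Hyperplanes in general position, cut off by a large simplex, show that $q\geq d+1$ is necessary. It is also not enough to bound $\phi_\cF(d-1)$. For $d=2$, choose a point in the plane for each triple in $[n]$, and let $A_i$ be a generic simple polygonal path through the points of the triples that contain $i$. The paths are contractible and any three of them meet, but no four do, so the piercing number is at least $n/3$.

One step of our proof resembles a result of Kim and Lew \cite{KL21}. Motivated by the tolerant Helly theorem of Montejano and Oliveros \cite{MO11}, they showed that allowing a number of exceptional sets keeps homology under control, independently of the size of the family. Their method is to build the tolerant object in steps whose relative chain complexes are shifted copies of simpler ones, and to assemble the steps by long exact sequences. We consider the set of points that lie in all but a given \emph{fraction} of the sets. Its homology can be large, but only a bounded part of it survives a further increase of the tolerance (Proposition \ref{prop:tolerance}). These tolerance sets take the place of the intersections of many sets. The remaining obstructions are boundedly many cohomology classes, and we remove them using Steenrod squares (Theorem \ref{thm:nil}).

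\subsection{Organization}
Section \ref{sec:background} collects the facts that we use about homology, Steenrod squares and Koszul complexes. In Section \ref{sec:tolerance} we bound the homology of tolerance sets. In Section \ref{sec:nil} we prove the nilpotence theorem. Section \ref{sec:nets} contains the proof of Theorem \ref{thm:nets}. In Section \ref{sec:pq} we prove the fractional Helly bound that we need, and deduce Theorem \ref{thm:pq}.

\section{Background}\label{sec:background}

Homology and cohomology have coefficients in $\F=\F_2$ unless we say otherwise. Extending the field changes neither Betti numbers nor ranks of induced maps. For subcomplexes $A_1,\dots,A_n$ of $X$ and $I\subset[n]$ we write $A_I=\bigcap_{i\in I}A_i$, with $A_\varnothing=X$.

\subsection{Homology and sheaves}

\begin{lemma}\label{lem:union}
If $A_1,\dots,A_m$ belong to a $(d,b)$-family, then $\beta(A_1\cup\dots\cup A_m)\leq 2^mb$.
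\end{lemma}
\begin{proof}
By the Mayer--Vietoris spectral sequence, the $j$-th Betti number of the union is at most $\sum_{I\neq\varnothing}\dim H_{j-|I|+1}(A_I)$. For $j<d$ only sets with $|I|\leq d$ contribute. The $d$-th homology group of the union injects into $H_d(X)$.
\end{proof}

We use two standard facts about singular cohomology. If $O_1,\dots,O_r$ is an open cover of $Z$ and the class $\zeta_i\in H^*(Z)$ vanishes on $O_i$, then $\zeta_1\cdots\zeta_r=0$. Also, a non-zero homogeneous class on any space stays non-zero on some connected finite complex that maps to the space.

For compact Hausdorff spaces we use sheaf cohomology, which agrees with singular cohomology on finite complexes. Let $\pi\colon Y\to Z$ be a map of such spaces. The sheaf $R^q\pi_*\F$ has stalks $H^q(\pi^{-1}(z))$, and its formation commutes with base change. The Leray spectral sequence
\[
E_2^{p,q}=H^p(Z;R^q\pi_*\F)\ \Longrightarrow\ H^{p+q}(Y)
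\]
is natural in $\pi$. We denote its decreasing filtration by $F^pH^*(Y)$, so that $F^{j+1}H^j(Y)=0$. See \cite{Bre97}.

\subsection{Steenrod squares}

For a class $x$ of degree $j$, put $\St(x)=\sum_{i=0}^j\Sq^i(x)\,w^{j-i}$, where $w$ is a variable of degree $1$. By the Cartan formula, $\St$ is a ring homomorphism. It doubles degrees.

\begin{theorem}[Serre \cite{Ser53}]\label{thm:serre}
Let $B=K(\F,\ell)$ with $\ell\geq1$. Then $H^*(B)$ is a polynomial ring, with one generator $u_i$ of degree $1+2^{h_1}+\dots+2^{h_{\ell-1}}$ for each sequence $h_1\geq\dots\geq h_{\ell-1}\geq0$. The square-free monomials in the cohomology suspensions $\sigma_i$ of the $u_i$ form a basis of $H^*(\Omega B)$.
\end{theorem}

Here $\deg\sigma_i=\deg u_i-1$. For $\ell=1$, the class $\sigma_1$ is a non-constant function on the two components of $\Omega B$.

\begin{lemma}[see {\cite[Chapter 1]{Sch94}}]\label{lem:detect}
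A linear combination of Steenrod operations that vanishes on $t_1\cdots t_j\in H^*((\R P^\infty)^j)=\F[t_1,\dots,t_j]$ vanishes on every class of degree $j$.
\end{lemma}

\subsection{Koszul complexes}\label{sec:koszul}

Let $\K$ be an infinite field of characteristic $2$, and let $P=\K[y_1,\dots,y_a]$, with graded pieces $P_j$. Let $\lambda_1,\dots,\lambda_n$ be linear forms in \emph{general position}, meaning that any $a$ or fewer of them are linearly independent. Fix $t\geq1$. For $F\subset[n]$, let $K(F)$ be the chain complex
\[
K_p(F)=\bigoplus_{I\subset F,\ |I|=p}P_{t-p}\,e_I,\qquad \partial(fe_I)=\sum_{i\in I}\lambda_if\,e_{I\setminus\{i\}}.
\]
Generic linear forms enter face enumeration through the work of Stanley \cite{Sta75} and Kalai \cite{Kal84}. We need only the following.

\begin{lemma}\label{lem:koszul}
If $|F|\leq a$, the homology of $K(F)$ is concentrated in degree $0$, where it is $\bigl(P/(\lambda_i:i\in F)\bigr)_t$. If $|F|\geq a$, it is concentrated in degree $t$.
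\end{lemma}
\begin{proof}
$K(F)$ is the part of total degree $t$ of the Koszul complex of $(\lambda_i)_{i\in F}$. In the first case this is a regular sequence. In the second, a linear change turns it into $y_1,\dots,y_a,0,\dots,0$, so all Koszul homology has polynomial degree $0$.
\end{proof}

\section{Homology of tolerance sets}\label{sec:tolerance}

Let $C_1,\dots,C_n$ be subcomplexes of a finite complex $Y$, with repetitions allowed. For a simplex $\sigma$, put $F(\sigma)=\{i:\sigma\in C_i\}$. For a probability distribution $\nu$ on $[n]$ and $0<s\leq1$, the \emph{tolerance set}
\[
U_\nu(s)=\{\sigma\in Y:\ \nu(F(\sigma))\geq s\}
\]
is a subcomplex of $Y$. Its points are common to the family if we may discard sets of total weight $1-s$. Clearly,
\begin{equation}\label{eq:lip}
U_\nu(s+\delta)\subset U_{\nu'}(s)\qquad\text{whenever }\|\nu-\nu'\|_1\leq\delta.
\end{equation}

A \emph{labelled complex} is a finite-dimensional chain complex $L$ over $\K$ with a homogeneous basis, in which each basis element $e$ has a label $I(e)\subset[n]$, and $\partial e$ involves only elements with labels contained in $I(e)$. The basis elements with labels contained in $F$ span a subcomplex $L(F)$. For example, $K([n])$ is a labelled complex if $fe_I$ has label $I$ for each monomial $f$. Tensor products are labelled by unions of labels, so that $(L\otimes L')(F)=L(F)\otimes L'(F)$.

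For a subcomplex $Y'\subset Y$, define
\[
\Ch(Y';L)=\bigoplus_{\sigma\in Y'}\sigma\otimes L(F(\sigma)).
\]
This is a subcomplex of the tensor product of the chain complex of $Y'$ with $L$. We denote its homology by $H_*(Y';L)$, and define the homology of pairs in the usual way. The first part of the next lemma resembles the relative homology computation in \cite[Section 3]{KL21}.

\begin{lemma}\label{lem:filter}
\begin{enumerate}
\item[(i)] If $H_{q-\dim\sigma}(L(F(\sigma)))=0$ for all $\sigma\in Y'\setminus Y''$, then $H_q(Y',Y'';L)=0$.
\item[(ii)] There is a spectral sequence $E^1_{p,j}=\bigoplus_{\deg e=p}H_j(C_{I(e)};\K)\Rightarrow H_{p+j}(Y;L)$, where $e$ ranges over the basis of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), add the simplices of $Y'\setminus Y''$ one at a time, in order of dimension. The relative chain complex at the step $\sigma$ is a copy of $L(F(\sigma))$ shifted by $\dim\sigma$. Now apply the long exact sequences. For (ii), note that $\sigma\otimes e$ belongs to $\Ch(Y;L)$ exactly when $\sigma\in C_{I(e)}$, and filter by the degree of $e$.
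\end{proof}

\begin{proposition}\label{prop:tolerance}
Let $D\geq1$ and $\dim Y\leq D$, and suppose that $\beta(C_I)\leq b'$ whenever $|I|\leq D(D+1)$. Let $0<s<s'\leq1$ and $\gamma=s'-s$. Then, for all $\nu$ and $q$, the map $H_q(U_\nu(s'))\to H_q(U_\nu(s))$ has rank at most $b'\,2^D(9/\gamma)^{D(D+1)}$.
\end{proposition}
\begin{proof}
We may assume $0\leq q\leq D$. Put $t=D+1$. Suppose first that $\nu$ is uniform and $n\geq t$. Write $U=U_\nu(s)$, $U'=U_\nu(s')$, $a=\lceil s'n\rceil$ and $a'=\lceil sn\rceil-1$. Then $|F(\sigma)|\geq a$ on $U'$, $|F(\sigma)|\leq a'$ outside $U$, and $a-a'>\gamma n$.

Choose linear forms $\lambda_1,\dots,\lambda_n,g_1,\dots,g_{a-a'}$ in general position in $a$ variables. Let $V\subset P_t$ be the span of the monomials of degree $t$ in the $g_i$. Define $L$ by
\[
L_{-1}=K_0([n]),\qquad L_0=V\oplus K_1([n]),\qquad L_p=K_{p+1}([n])\quad(p\geq1),
\]
with the Koszul differential and the inclusion $V\to K_0([n])=P_t$. The basis of $V$ gets the empty label. The projection $L\to V$ is a chain map, and its kernel is $K([n])$ shifted down by one. Let $M=L^{\otimes D}$ and $W=V^{\otimes D}$, and let $M'$ be the kernel of $M\to W$, which is again a labelled complex.

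If $|F|\leq a'$, then $V$ injects into $H_0(K(F))$, by general position. By Lemma \ref{lem:koszul}, $L(F)$ has homology only in degree $-1$, so $M(F)$ has homology only in degree $-D$. Lemma \ref{lem:filter}(i) gives $H_{q+1}(Y,U;M)=0$. Hence $H_q(U;M)$ injects into $H_q(Y;M)$, and Lemma \ref{lem:filter}(ii) gives
\[
\dim H_q(U;M)\leq b'(\dim L)^D,
\]
because the labels of $M$ have size at most $tD$.

If $|F|\geq a$, the shifted copy of $K(F)$ has homology only in degree $t-1=D$. The complex $M'(F)$ is filtered by tensor products of copies of $V$ and at least one such shifted copy, so it has homology only in degrees $D$ and higher. Therefore $H_{q-1}(U';M')=0$, and $H_q(U';M)\to H_q(U')\otimes W$ is onto.

Let $\rho$ be the rank of $H_q(U')\to H_q(U)$. It follows that the composite
\[
H_q(U';M)\to H_q(U;M)\to H_q(U)\otimes W
\]
has rank $\rho\,(\dim V)^D$. Thus $\rho\leq b'(\dim L/\dim V)^D$. Counting monomials, we get $\dim V\geq(\gamma n)^t/t!$ and $\dim L\leq2(3n)^t/t!$. So $\rho\leq b'\,2^D(3/\gamma)^{tD}$.

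By repeating sets, the same bound holds for every rational distribution. For general $\nu$, choose a rational $\nu'$ with $\|\nu-\nu'\|_1\leq\gamma/3$. By \eqref{eq:lip}, the inclusion $U_\nu(s')\subset U_\nu(s)$ factors through $U_{\nu'}(s'-\gamma/3)\subset U_{\nu'}(s+\gamma/3)$.
\end{proof}

\section{A nilpotence theorem}\label{sec:nil}

Fix $e,\ell\geq1$, and put $B=K(\F,\ell)$ and $\Lambda=H^*(B)$. An \emph{instance} is a finite complex $Z$ with a map $u\colon Z\to B$. Let $Z_u\to Z$ be the homotopy fibre of $u$. The class in $H^\ell(Z)$ represented by $u$ vanishes on $Z_u$. Call $\zeta\in H^e(Z)$ \emph{admissible} if $\Sq^i\zeta=0$ for all $i>0$ and $\zeta$ vanishes on $Z_u$.

\begin{theorem}\label{thm:nil}
There is an integer $N=N(e,\ell)$ such that, in every instance, every product of $N$ admissible classes is zero.
\end{theorem}

The case $\ell=1$ shows the mechanism. By the Gysin sequence, an admissible class has the form $\zeta=u\theta$. Hence $w^e\zeta=\St(\zeta)=u(w+u)\St(\theta)$, and substituting $w=u$ gives $u^e\zeta=0$. So any product of $e+1$ admissible classes vanishes.

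For general $\ell$, divisibility by $u$ has to be replaced by a condition on Koszul objects. The argument with prime ideals below is modelled on the tensor nilpotence theorems in \cite{Tho97,Bal10}. The action of Steenrod operations on prime ideals goes back to Serre and Quillen, see \cite{Qui71}, and their description by additive polynomials to Milnor \cite{Mil58}.

\subsection{Koszul objects}

We work in the bounded derived category of sheaves of $\F$-vector spaces on $Z$, and in that of sheaves of $\F[G]$-modules on $Z$, where $G=\mathbb Z/2$. We call the second category the equivariant one. Tensor products are over $\F$, and $\one$ is the constant sheaf. The graded endomorphism ring of $\one$ is $H^*(Z)$ in the first category and $H^*(Z)[w]$ in the second. For any object $E$, the ring $\End^*(E)$ is an algebra over it, via $a\mapsto a\otimes1_E$. We say that $a$ \emph{kills} $E$ if $a\otimes1_E=0$. If $E$ has trivial action, its equivariant endomorphism ring is $\End^*(E)[w]$.

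For $x$ of degree $j$, choose an exact triangle
\[
\one[-j]\xrightarrow{\ x\ }\one\xrightarrow{\ \eta_x\ }E_x\longrightarrow\one[1-j].
\]
For a finite list $S$ of homogeneous classes, let $E_S=\bigotimes_{x\in S}E_x$. In particular, $E_\varnothing=\one$.

\begin{lemma}\label{lem:kill}
\begin{enumerate}
\item[(i)] If $a$ kills $E$, it kills every $E\otimes E'$. If $a$ and $a'$ kill two terms of an exact triangle, then $aa'$ kills the third.
\item[(ii)] $x^2$ kills $E_x$.
\item[(iii)] If $a$ kills $E\otimes E_x$, then $a\otimes1_E\in x\End^*(E)$.
\item[(iv)] If $x$ kills $E$, then $1_E\otimes\eta_x$ has a left inverse.
\item[(v)] If $a\in H^*(Z)$ kills $E_S$, then $w^{|S|}\St(a)$ kills $E_{\St(S)}$ in the equivariant category.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i)--(iv) follow from the long exact sequences of $\operatorname{Hom}$, since multiplication by a class commutes with all morphisms. For instance, the action of $x$ on $E_x$ vanishes when preceded by $\eta_x$, so it factors through $E_x\to\one[1-j]$. That morphism is annihilated by $x$, which gives (ii).

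For (v), let $Q(E)=E\otimes E$, with $G$ exchanging the factors. This functor on complexes preserves quasi-isomorphisms, so it passes to the derived categories. It preserves tensor products and zero morphisms. On $H^*(Z)$ it is $\St$, by the construction of the Steenrod squares (see \cite{Eps66}). Therefore $\St(a)$ kills $\bigotimes_{x\in S}Q(E_x)$.

Represent $x$ by an inclusion of complexes $A\subset A'$ with quotient $E_x$. Then $E_{\St(x)}\cong Q(A')/Q(A)$, and this complex maps onto $Q(E_x)$ with kernel
\[
(A\otimes E_x)\oplus(E_x\otimes A)\cong\F[G]\otimes A\otimes E_x.
\]
The class $w$ kills $\F[G]$, and hence this kernel. By (i), we can replace the factors $Q(E_x)$ by $E_{\St(x)}$ one at a time, at the cost of one factor $w$ each.
\end{proof}

\subsection{Null elements}

Elements of $\Lambda$ define classes in every instance. Let $S$ be a finite set of homogeneous elements of $\Lambda$. A homogeneous $f\in\Lambda$ is \emph{$S$-null} if there is an $m$ such that, in every instance and for all admissible $\zeta_1,\dots,\zeta_m$, the class $f^m\zeta_1\cdots\zeta_m$ kills $E_S$. For infinite $S$, we require this for some finite subset of $S$. Let $\cN(S)$ be the span of the $S$-null elements. A homogeneous ideal in place of $S$ stands for its set of homogeneous elements. We define $\cN_w(S)\subset\Lambda[w]$ in the same way, using the equivariant category.

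Theorem \ref{thm:nil} says that $1\in\cN(\varnothing)$.

\begin{lemma}\label{lem:cut}
$\cN(S)$ is a homogeneous radical ideal whose homogeneous elements are the $S$-null ones. It contains $S$ and increases with $S$. If $f$ is homogeneous, $f\in\cN(S\cup S')$, and $fy\in\cN(S)$ for all $y\in S'$, then $f\in\cN(S)$. The same statements hold for $\cN_w$.
\end{lemma}
\begin{proof}
The first two sentences follow from the binomial theorem and Lemma \ref{lem:kill}(i),(ii). For the third, we may assume that $S$ is finite and, by induction, that $S'=\{y\}$. Take an $m$ that works for both hypotheses. By Lemma \ref{lem:kill}(iii), each $f^m\zeta_1\cdots\zeta_m$ is divisible by $y$ in $\End^*(E_S)$. A product of $m$ such classes is divisible by $y^m$. Multiplying by one more such class gives zero, since $fy$ is $S$-null.
\end{proof}

\begin{lemma}\label{lem:origin}
There are homogeneous $u_1,\dots,u_c\in\Lambda$ of positive degree, with $c\geq1$, such that $1\in\cN(\{u_1,\dots,u_c\})$.
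\end{lemma}
\begin{proof}
Let $S=\{u_1,\dots,u_c\}$ consist of the generators in Theorem \ref{thm:serre} of degree at most $M+1$. Since $c\leq(1+\log_2M)^{\ell-1}$, we can fix $M\geq\ell$ such that $(c+1)e\leq M$.

Let $\pi$ be a universal principal bundle over $B$ with fibre $\Omega B$, and put $\mathcal P=R\pi_*\F$. Each $u_i$ vanishes on the contractible total space. So the unit $\one\to\mathcal P$ extends to a morphism $E_{u_i}\to\mathcal P$, whose image on stalk cohomology is spanned by $1$ and $\sigma_i$. The product of these morphisms is a morphism $E_S\to\mathcal P$. On stalk cohomology it is the inclusion of the span of the square-free monomials in $\sigma_1,\dots,\sigma_c$. Its cone therefore has cohomology sheaves only in degrees greater than $M$. Pulling back to an instance, we obtain an $H^*(Z)$-linear map $H^*(Z;E_S)\to H^*(Z_u)$ that is injective in degrees at most $M$. Consequently, every admissible $\zeta$ satisfies
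\begin{equation}\label{eq:range}
\zeta\cdot H^j(Z;E_S)=0\qquad\text{whenever }j+e\leq M.
\end{equation}

The octahedral axiom gives an exact triangle $E_x[-\deg x]\to E_{x^2}\to E_x$. Represent it by a short exact sequence of complexes for each $x\in S$, and take the tensor product. This filters $E'=\bigotimes_iE_{u_i^2}$ in $c+1$ steps, each quotient being a direct sum of objects $E_S[-r]$ with $r\geq0$. Start with the class $\eta=\bigotimes_i\eta_{u_i^2}\in H^0(Z;E')$. By \eqref{eq:range}, each of $c+1$ successive multiplications by admissible classes moves it one step down the filtration. Hence $\zeta_1\cdots\zeta_{c+1}\eta=0$.

Each $u_i^2$ kills $E_S$. By Lemma \ref{lem:kill}(iv), the morphism $1_{E_S}\otimes\eta$ has a left inverse. Therefore $\zeta_1\cdots\zeta_{c+1}$ kills $E_S$.
\end{proof}

\subsection{Closed prime ideals}

Call a homogeneous prime ideal $\fp\subset\Lambda$ \emph{closed} if $\cN(\fp)=\fp$. Closed primes of $\Lambda[w]$ are defined using $\cN_w$.

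\begin{lemma}\label{lem:exists}
If $1\notin\cN(\varnothing)$, then $\Lambda$ has a closed prime.
\end{lemma}
\begin{proof}
By Zorn's lemma, there is a maximal set $S$ of homogeneous elements with $1\notin\cN(S)$. Put $\fp=\cN(S)$. If $y\notin S$ is homogeneous, then $1\in\cN(S\cup\{y\})$, and so $y\notin\fp$ by Lemma \ref{lem:cut}. Thus $S$ is the set of homogeneous elements of $\fp$, and $\cN(\fp)=\fp$. If $y\notin S$ and $fy\in\fp$ with $f$ homogeneous, then $f\in\cN(S\cup\{y\})$, and Lemma \ref{lem:cut} gives $f\in\fp$. So $\fp$ is prime.
\end{proof}

\begin{lemma}\label{lem:move}
Let $\fp\subset\Lambda$ be a closed prime, and let $\fq\subset\Lambda[w]$ be a homogeneous prime with $\fq\cap\Lambda=\fp$. Then $\fq$ is closed. If $w\notin\fq$, then $\St^{-1}(\fq)$ is a closed prime of $\Lambda$.
\end{lemma}
\begin{proof}
Suppose that $f\in\cN_w(\fq)\setminus\fq$ is homogeneous.

Assume first that $\fq=\fp[w]$. By Lemma \ref{lem:cut}, $f\in\cN_w(S)$ for a finite set $S\subset\fp$. The object $E_S$ has trivial action, so its equivariant endomorphism ring is $\End^*(E_S)[w]$. Hence, for some $m$, all coefficients of $f^m$ lie in $\cN(S)\subset\fp$. This gives $f\in\fq$, a contradiction.

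Otherwise, choose a homogeneous $g\in\fq\setminus\fp[w]$ of least degree $r$ in $w$. Then $r\geq1$, and the leading coefficient $g_r$ is not in $\fp$. By division with remainder, every homogeneous $y\in\fq$ has $g_r^jy\in(g)+\fp[w]$ for some $j$. So $g_ry\in\cN_w(\fp\cup\{g\})$, and Lemma \ref{lem:cut} gives $g_rf\in\cN_w(\fp\cup\{g\})$.

Let $\kappa$ be the fraction field of $\Lambda/\fp$. In $\kappa[w]$, the polynomial $g$ generates the maximal ideal determined by $\fq$, and this ideal does not contain $g_rf$. Clear denominators in a B\'ezout identity and take a homogeneous component. We obtain a homogeneous $l\in\Lambda\setminus\fp$ in the ideal $\fp[w]+(g,g_rf)$. Thus $l\in\cN_w(S\cup\{g\})$ for a finite set $S\subset\fp$. By Lemma \ref{lem:kill}(iii), there is an $m$ such that, in every instance and for all admissible $\zeta_i$,
\[
l^m\zeta_1\cdots\zeta_m=g\,h\qquad\text{for some homogeneous }h\in\End^*(E_S)[w].
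\]
The degree of $h$ does not depend on the instance. Also, $\End^j(E_S)=0$ for $j$ below a bound that depends only on the degrees of the elements of $S$. Hence the degree of $h$ in $w$ is at most some $J$ that does not depend on the instance. The left-hand side does not involve $w$. Comparing the coefficients of $w^{r+J},\dots,w^r$ in turn gives $g_r^{J+1}h=0$. So $g_r^{J+1}l^m\zeta_1\cdots\zeta_m$ kills $E_S$, and $g_rl\in\cN(S)\subset\fp$. This is again a contradiction, so $\fq$ is closed.

Now suppose that $w\notin\fq$. Let $f$ be $S$-null, where $S\subset\St^{-1}(\fq)$. Admissible classes satisfy $\St(\zeta)=w^e\zeta$. By Lemma \ref{lem:kill}(v), we get $w\St(f)\in\cN_w(\St(S))\subset\fq$. Hence $f\in\St^{-1}(\fq)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
Suppose that $1\notin\cN(\varnothing)$. We will find a closed prime that contains the classes $u_1,\dots,u_c$ of Lemma \ref{lem:origin}. Such a prime would contain $1$, which is absurd.

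For a ring homomorphism $\varphi$ to a field, let $\fp(\varphi)$ be the prime ideal generated by the homogeneous elements of its kernel. By Lemma \ref{lem:exists}, there are an algebraically closed field $\K$ and a homomorphism $\varphi\colon\Lambda\to\K$ with $\fp(\varphi)$ closed. We extend $\varphi$ to $\Lambda\otimes\K$ linearly. For $(a,a')\in\K^2\setminus\{0\}$, define a $\K$-linear ring endomorphism of cohomology with coefficients in $\K$ by
\[
T_{a,a'}(x)=\sum_i a^{j-i}(a')^i\Sq^i(x)\qquad(x\text{ an $\F$-class of degree }j).
\]

We claim that $\fp(\varphi T_{a,a'})$ is closed as well. If $a'=0$ or $a=0$, then $T_{a,a'}(x)$ is a non-zero multiple of $x$ or of $x^2$, and the prime does not change. Otherwise, extend $\varphi$ to a homomorphism $\psi$ on $\Lambda[w]$ by $\psi(w)=a/a'$. Then $\varphi T_{a,a'}(x)=(a')^j\psi(\St(x))$. So $\fp(\varphi T_{a,a'})=\St^{-1}(\fp(\psi))$, and this prime is closed by Lemma \ref{lem:move}. By induction, $\fp(\varphi T)$ is closed for every composite $T$ of such maps.

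On a class $t$ of degree one, $T_{a,a'}(t)=at+a't^2$. Every non-zero polynomial
\[
h(t)=h_0t+h_1t^2+\dots+h_ct^{2^c}
\]
over $\K$ is a composite of non-zero polynomials of this form. Indeed, unless $h$ is linear, it factors through $t^2+\omega t$, where $\omega$ is a non-zero root of $h$ if there is one, and $\omega=0$ otherwise. So for each such $h$ there is a composite $T_h$ with $T_h(t)=h(t)$.

On classes of degree $j$, the map $T_h$ is a $\K$-linear combination of Steenrod operations, and it sends $t_1\cdots t_j$ to $h(t_1)\cdots h(t_j)$. By Lemma \ref{lem:detect}, the element $T_h(x)$, for a fixed $x$ of degree $j$, is obtained from this product by a linear map that does not depend on $h$. Therefore $\varphi T_h(x)$ is a form of degree $j$ in $h_0,\dots,h_c$. The $c$ forms $\varphi T_h(u_1),\dots,\varphi T_h(u_c)$ in $c+1$ variables have a common zero $h\neq0$. For this $h$, the closed prime $\fp(\varphi T_h)$ contains $u_1,\dots,u_c$.
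\end{proof}

\section{Proof of Theorem \ref{thm:nets}}\label{sec:nets}

Let $\cF=\{A_1,\dots,A_n\}$ be an $\eps$-heavy $(d,b)$-family in $X$, and suppose that $\tau(\cF)>k$. We will reach a contradiction when $k$ is large in terms of $d$, $b$ and $\eps$.

\subsection{Passing to complements}

Put $D=2d+1$. After subdividing, we may regard $X$ as a subcomplex of a triangulation of the sphere $S^D$. Let $Y$ be the barycentric subdivision of this triangulation. Let $C_i\subset Y$ be the subcomplex induced by the barycentres of the simplices that are not in $A_i$. For $I\neq\varnothing$, the complex $C_I$ is a deformation retract of $S^D\setminus\bigcup_{i\in I}A_i$. By Alexander duality and Lemma \ref{lem:union}, the hypothesis of Proposition \ref{prop:tolerance} holds with $b'=2^{D(D+1)}b$. From now on, tolerance sets refer to $C_1,\dots,C_n$. We need two observations.

First, \emph{any $k$ points of $S^D$ lie in a common $C_i$}. A simplex of $Y$ is a chain $\sigma_0\subset\dots\subset\sigma_j$, and it lies in $C_i$ exactly when $A_i$ misses the barycentre of $\sigma_0$. Since $\tau(\cF)>k$, any $k$ such barycentres are missed by some $A_i$.

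Second, \emph{$H^D(U_\nu(s))=0$ for all $\nu$ and all $s>1-\eps$}. Some point lies in sets $A_i$ of total $\nu$-weight at least $\eps$, and it lies in none of the corresponding $C_i$. So $U_\nu(s)$ is a proper subcomplex of the sphere.

Let $\Delta$ be the simplex of probability distributions on $[n]$, and let
\[
Z_0=\{(x_1,\dots,x_k,\nu)\in(S^D)^k\times\Delta:\ x_1,\dots,x_k\in C_i\text{ whenever }\nu(i)>0\}.
\]
This is a compact polyhedron. By the first observation, the fibres of $Z_0\to(S^D)^k$ are non-empty simplices, so this map is an isomorphism on cohomology by the Vietoris--Begle theorem. Let $\xi$ generate $H^D(S^D)$, and put $\xi_c=x_c^*\xi$. Then $\xi_1\cdots\xi_k\neq0$ on $Z_0$. All positive Steenrod squares vanish on the $\xi_c$, and hence on their products.

A \emph{base} is a finite complex $Z$ with a map to $Z_0$. Its \emph{weight} is the largest number of distinct classes $\xi_c$ whose product is non-zero on $Z$. Thus $Z_0$ has weight $k$.

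\begin{lemma}\label{lem:bases}
For all $R,p,m\geq1$ there is an $m'=m'(D,R,p,m)$ with the following properties. Let $Z$ be a base of weight at least $m'$.
\begin{enumerate}
\item[(i)] If $Z$ is covered by $R+1$ open sets, then some connected base of weight at least $m$ maps into one of them.
\item[(ii)] If $Z$ is connected, $\cL$ is a locally constant sheaf on $Z$ of rank at most $R$, and $v\in H^p(Z;\cL)$, then $v$ vanishes on some base $Z'\to Z$ of weight at least $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), split a non-zero product of $(R+1)m$ classes into $R+1$ products of $m$ classes, one for each open set. They cannot all vanish on their open sets.

For (ii), suppose first that $\cL=\F$, and represent $v$ by a map $Z\to K(\F,p)$. Split a non-zero product of $N(mD,p)\,m$ classes into products of $m$ classes. By Theorem \ref{thm:nil}, one of these is non-zero on the homotopy fibre $Z_v$. It stays non-zero on some connected finite complex $Z'$ that maps to $Z_v$.

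In general, the monodromy group of $\cL$ is finite. Pass to the covering of $Z$ that corresponds to a Sylow $2$-subgroup. It has odd degree, so by the transfer it has the same weight. Now the monodromy group is a $2$-group, so $\cL$ has a filtration of length at most $R$ with quotients $\F$. Apply the first case to the image of $v$ in the top quotient. On the new base, $v$ comes from the next term of the filtration. After at most $R$ repetitions, $v$ vanishes.
\end{proof}

\subsection{Varying the distribution}

Let $\cU(s)=\{(\nu,x):x\in U_\nu(s)\}$, a compact subset of $\Delta\times S^D$. Let $\cH^q_s$ be the $q$-th direct image of $\F$ under $\cU(s)\to\Delta$. Its stalk at $\nu$ is $H^q(U_\nu(s))$, and for $s<s'$ there is a restriction map $\cH^q_s\to\cH^q_{s'}$.

\begin{lemma}\label{lem:local}
Let $0<s<s'\leq1$ and $q\geq0$. There are an integer $R\geq1$, depending only on $d$, $b$ and $s'-s$, and a cover of $\Delta$ by $R+1$ open sets, on each of which $\cH^q_s\to\cH^q_{s'}$ factors through a locally constant sheaf of rank at most $R$.
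\end{lemma}
\begin{proof}
Put $\gamma=(s'-s)/3$, and let $R$ be the bound of Proposition \ref{prop:tolerance} for the gap $\gamma$, rounded up. Put $\delta=\gamma/(2R+2)$. For $0\leq j\leq2R+2$, let
\[
r_j=s+\gamma-j\delta,\qquad r'_j=s'-\gamma+j\delta,
\]
and let $\cL_j$ be the image of $\cH^q_{r_j}\to\cH^q_{r'_j}$. The map $\cH^q_s\to\cH^q_{s'}$ factors through every $\cL_j$. The dimension $\rho_j(\nu)$ of the stalk of $\cL_j$ at $\nu$ is at most $R$ and does not increase with $j$. So, for each $\nu$, there is an odd $j$ with $\rho_{j-1}(\nu)=\rho_{j+1}(\nu)$. It suffices to show that $\cL_j$ is then constant near $\nu$.

Let $V(r)$ be the constant sheaf with value $H^q(U_\nu(r))$. On the $\delta$-neighbourhood of $\nu$, the inclusions \eqref{eq:lip} give maps
\[
V(r_{j+1})\to\cH^q_{r_j}\to V(r_{j-1})\to V(r'_{j-1})\to\cH^q_{r'_j}\to V(r'_{j+1}).
\]
Let $W$ be the image of the middle map, a constant sheaf. The whole composite has the same rank as the middle map. So $V(r_{j+1})$ maps onto $W$, and $W$ injects into $V(r'_{j+1})$. Therefore $\cH^q_{r_j}$ maps onto $W$, and $W$ injects into $\cH^q_{r'_j}$. That is, $\cL_j\cong W$.
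\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nets}]
For a base $Z$, let $\cU_Z(s)\subset Z\times S^D$ be the pullback of $\cU(s)$ along $Z\to Z_0\to\Delta$. We regard $\xi$ as a class on $\cU_Z(s)$, and use the Leray filtration of the projection to $Z$. Put
\[
s_p=1-\eps+\frac{p\,\eps}{D+1}\qquad(1\leq p\leq D+1).
\]
We prove the following by induction on $p$: \emph{for every $m$, if $k$ is large in terms of $d,b,\eps$ and $m$, then there is a base $Z$ of weight at least $m$ with $\xi\in F^pH^D(\cU_Z(s_p))$.}

For $p=1$, take $Z=Z_0$. By the second observation, $\cH^D_{s_1}=0$, and so $E_2^{0,D}=0$.

Assume the statement for some $p\leq D$, and let $Z$ be such a base of sufficiently large weight. The image of $\xi$ in $E_\infty^{p,D-p}$ is represented by a class
\[
v\in E_2^{p,D-p}=H^p(Z;\cH^{D-p}_{s_p}).
\]
Apply Lemma \ref{lem:local} with $s=s_p$, $s'=s_{p+1}$ and $q=D-p$. By Lemma \ref{lem:bases}(i), we may pass to a connected base of large weight on which $\cH^{D-p}_{s_p}\to\cH^{D-p}_{s_{p+1}}$ factors through a locally constant sheaf $\cL$ of rank at most $R$. By Lemma \ref{lem:bases}(ii), the image of $v$ in the cohomology of $\cL$ vanishes on a further base $Z'$ of weight at least $m$. Thus $v$ maps to zero in the $E_2$-term for $\cU_{Z'}(s_{p+1})\to Z'$. By naturality, $\xi\in F^{p+1}H^D(\cU_{Z'}(s_{p+1}))$. This completes the induction.

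Now take $p=D+1$ and $m=1$. We obtain a base $Z$ on which some $\xi_c$ is non-zero, while $\xi=0$ on $\cU_Z(1)$. But by the definition of $Z_0$, the map $z\mapsto(z,x_c(z))$ is a section of $\cU_Z(1)\to Z$, and it pulls $\xi$ back to $\xi_c$. This is a contradiction.
\end{proof}

\section{The $(p,q)$-theorem}\label{sec:pq}

It remains to show that the $(p,q)$-property makes a family $\eps$-heavy. For this we need the conclusion of Conjecture \ref{conj:km} for $(d,b)$-families, which follows quickly from Lemma \ref{lem:filter}.

\begin{proposition}\label{prop:fh}
Let $A_1,\dots,A_n$ be members of a $(d,b)$-family, with repetitions allowed, and let $r$ be the largest number of them with a common point. Then at most $(d+1)\,b\,r\,n^d$ sets $I\subset[n]$ of size $d+1$ have $A_I\neq\varnothing$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:filter} to the subcomplexes $A_i$ of $X$ and to $L=K([n])$, with $a=r$ variables and $t=d+1$. Every simplex has $|F(\sigma)|\leq r$ and $\dim\sigma\leq d$. By Lemmas \ref{lem:koszul} and \ref{lem:filter}(i), $H_{d+1}(X;L)=0$. In the spectral sequence
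\[
E^1_{p,j}=\bigoplus_{|I|=p}H_j(A_I;\K)\otimes P_{d+1-p},
\]
the term $E^1_{d+1,0}$ receives no differentials and does not survive. The differentials leaving it land in subquotients of the terms $E^1_{d-j,j}$ with $0\leq j\leq d$. Hence
\[
\sum_{|I|=d+1}\dim H_0(A_I)\leq\sum_{j=0}^d\binom{n}{d-j}\,b\,r^{j+1}\leq(d+1)\,b\,r\,n^d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pq}]
We follow the counting argument of \cite{AK92}. Let $\nu$ be a rational probability distribution on $\cF$. Represent it as the uniform distribution on a list of $n\geq p'$ members, where $p'=(p-1)d+1$. Any $p'$ entries of the list include either $d+1$ copies of one member or $p$ distinct members. In both cases, $d+1$ of the entries have a common point. So the number of intersecting $(d+1)$-tuples is at least
\[
\binom{n}{d+1}\Big/\binom{p'}{d+1}\geq(n/p')^{d+1}.
\]
By Proposition \ref{prop:fh}, some point lies in members of total weight at least
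\[
\eps=\frac{1}{(d+1)\,b\,(p')^{d+1}}.
\]
By continuity, the same holds for every distribution. Thus $\cF$ is $\eps$-heavy, and Theorem \ref{thm:nets} applies.
\end{proof}

Two questions remain. The proof of Theorem \ref{thm:nil} gives no explicit value of $N(e,\ell)$, and it would be interesting to find a reasonable bound on $k(d,b,\eps)$. Also, Section \ref{sec:nil} depends on the characteristic, and we do not know whether Theorem \ref{thm:nets} holds when only the rational Betti numbers are bounded.

\end{document}
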